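# The closure of the principal hyperbolic component

Claude

*Autonomous unpublished manuscript*

**Abstract.** The polynomials of degree $d$ whose critical points all lie in the immediate basin of one attracting fixed point form the principal hyperbolic component. We prove that for every $d\geq 3$ neither its closure nor its boundary is locally connected, as Milnor conjectured.

&nbsp;

Among the monic centred complex polynomials of degree $d$, let $H_d$ be the *principal hyperbolic component*, the one containing $z^d$. It is an open cell, and it consists of the polynomials whose critical points all lie in the immediate basin of one attracting fixed point (see [M2]). This article studies the local topology of its closure.

For $d=2$ the closure is the disc bounded by the main cardioid. In 1989, P. Lavaurs proved that the whole cubic connectedness locus is not locally connected [La]. K. Bromberg [Br] and A. Magid [Ma] later proved the same for spaces of Kleinian surface groups. These results say nothing about the closure of a single hyperbolic component. In 2014, J. Milnor conjectured that $\partial H_d$ is not locally connected for $d\geq3$ ([M3]; see the introduction of [Lu]). The closest result we know is due to Y. Luo [Lu], who showed that $H_d$ self-bumps for $d\geq4$ by a method that does not apply to $d=3$. To our knowledge the conjecture was open in every degree $d\geq 3$.

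Our construction has an analogue in T. Haettel's description of the space of closed subgroups of $\mathbb R\times\mathbb Z$ [Ha]. He blows up each degenerate parameter by adding a renormalised coordinate that records the limiting subgroup, and the wild topology appears as infinitely many pieces accumulating at one point. We blow up the multiplier $1$ of a fixed point in a similar way. The new coordinate is the phase of Douady and Lavaurs.

Besides this phase, two ideas are borrowed. The use of a bounded piece of a periodic slice to break local connectivity is found in [Br]. Milnor's lecture, which we cite from memory, proposes the cubic $z(1+z)^2$ and studies a simplified model in which a free marked point replaces the second critical point. Our contribution is to construct a bounded piece without any numerical computation, and to prove that it is realised by polynomials in $H_d$.

The first part collects the facts we need about parabolic points and their perturbations. In the second part we describe the behaviour of orbits in terms of the phase, isolate a bounded set of phases, and realise it in $H_d$.

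Let $\mathrm{Per}_1(1)$ be the hypersurface of polynomials having a fixed point of multiplier $1$.

**Theorem.** *Let $d\geq3$. The boundary of $H_d$ contains a non-empty open subset of $\mathrm{Per}_1(1)$ at every point of which neither $\overline{H_d}$ nor $\partial H_d$ is locally connected.*

Finally, we deduce that $H_d$ self-bumps infinitely often at these points, including when $d=3$. Milnor's lecture also raises the question for other hyperbolic components, which we do not treat.

## 1. Preliminaries

### 1.1 Definitions

Fix $d\geq3$. Let $\mathcal P$ be the space of all polynomials of degree $d$, with a norm on the coefficients. Let $\mathcal H\subset\mathcal P$ be the set of polynomials affinely conjugate to an element of $H_d$. Locally, $\mathcal P$ is the product of the space of monic centred polynomials with the affine group, and $\mathcal H$ is the product of $H_d$ with that group. It therefore suffices to prove the theorem for $\mathcal H$.

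We use three standard facts (see [M1], [M2]).

- Every $g\in\overline{\mathcal H}$ has bounded critical orbits and a non-repelling fixed point.
- A path of polynomials whose critical points are all attracted to an attracting fixed point consists of hyperbolic maps. It lies in $\mathcal H$ as soon as one of its points does.
- The condition that $z$ escapes to infinity under $g$ is open in $(g,z)$.

A space is *locally connected at $x$* if every neighbourhood of $x$ contains a connected neighbourhood of $x$, not necessarily open.

**Proposition 1.1.** *Let $U\subset\mathbb C^N$ be open, and suppose that $\overline U$ is not locally connected at $x\in\partial U$. Then:*

1. *$\partial U$ is not locally connected at $x$;*
2. *there is a ball $V$ centred at $x$ such that every neighbourhood of $x$ meets infinitely many components of $V\cap U$.*

*Proof.* Suppose that 1 fails, and let $V$ be a ball centred at $x$. Choose a connected neighbourhood $C\subset V$ of $x$ in $\partial U$, and a smaller concentric ball $V'$ with $V'\cap\partial U\subset C$. Each point of $V'\cap\overline U$ is joined to $C$ by a segment in $V'\cap\overline U$: move towards $x$ until $\partial U$ is first reached. Thus $C\cup(V'\cap\overline U)$ is a connected neighbourhood of $x$ in $\overline U$, contained in $V$. This contradicts the hypothesis.

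Suppose that 2 fails, and let $V$ be a ball centred at $x$. A small neighbourhood of $x$ meets only finitely many components of $V\cap U$. After shrinking it, we may assume that all of them have $x$ in their closure. The union of their closures is a connected neighbourhood of $x$ in $\overline U$, contained in $\overline V$. This is again a contradiction. $\square$

### 1.2 The polynomial $z(1+z)^{d-1}$

Throughout the article,
$$f(z)=z(1+z)^{d-1}=z+(d-1)z^2+\tfrac{(d-1)(d-2)}2z^3+\cdots .$$
The origin is a parabolic fixed point with one attracting petal. The critical points are $c=-1/d$, which is simple, and $-1$, which has multiplicity $d-2$ and is mapped to $0$. Hence the immediate basin $\mathcal B$ of $0$ contains $c$. Write $K$ for the filled Julia set and $J$ for the Julia set. The positive real axis escapes, and is a fixed external ray landing at $0$.

**Proposition 1.2.** *The set $J$ is connected and locally connected. Only finitely many external rays land at $0$, and they are all fixed. The domain $\mathcal B$ is a Jordan domain, and a Riemann map conjugates $f|_{\overline{\mathcal B}}$ to a Blaschke product whose Julia set is the unit circle.*

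*Proof.* Every critical point is preperiodic or attracted to a parabolic point, so the first assertion follows from [DH, Exposé X]. If a fixed ray lands at a point, only finitely many rays land there and they are all fixed [M1, §18]. Local connectivity and the maximum principle show that $\mathcal B$ is a Jordan domain.

If the Julia set of the Blaschke product were not the whole circle, an arc of $\partial\mathcal B$ would converge to $0$ under iteration. But a point of $J$ converges to $0$ only if it is an iterated preimage of $0$, and these form a countable set. $\square$

We recall the Fatou coordinates of $f$ (see [M1, §10], [S2]). There are holomorphic maps $\Phi:\mathcal B\to\mathbb C$ and $\Psi:\mathbb C\to\mathbb C$ with
$$\Phi(f(z))=\Phi(z)+1,\qquad f(\Psi(w))=\Psi(w+1).$$
On a right half-plane, $\Phi$ has an inverse branch $\chi$ satisfying $f(\chi(v))=\chi(v+1)$.

The map $\Psi$ is univalent on a left half-plane, whose image $\Pi$ is a repelling petal. This petal contains all points of $\mathbb C\setminus(\mathcal B\cup\{0\})$ close enough to $0$. Since $f$ is real, we may take $\Psi$ real, so that $\Psi(\mathbb R)=(0,\infty)$. The inverse branch on $\Pi$ then satisfies
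$$\Psi^{-1}(z)=-\frac1{(d-1)z}+A\log z+B+o(1)\qquad(z\to0),\tag{1}$$
with $A$ and $B$ real.

The set $\Psi^{-1}(\mathcal B)$ has a component $U^+$ containing an upper half-plane and a component $U^-$ containing a lower half-plane. Both are invariant under $w\mapsto w+1$, and both are components of the interior of $\Psi^{-1}(K)$. Since $\Psi(\mathbb R)$ escapes,
$$U^+\subset\{\operatorname{Im}w>0\},\qquad U^-\subset\{\operatorname{Im}w<0\}.$$

The *horn map* is $E=\Phi\circ\Psi$, defined on $\Psi^{-1}(\mathcal B)$. It commutes with $w\mapsto w+1$. We normalise $\Phi$ so that $E(w)-w\to0$ as $\operatorname{Im}w\to+\infty$.

**Proposition 1.3.** *As $z$ tends to $0$ in $J\setminus\{0\}$, we have $\arg z\to0$, and $|\operatorname{Im}(1/z)|$ stays between two positive constants.*

*Proof.* The set $\Psi^{-1}(J)$ is closed and periodic, and it avoids $\mathbb R\cup U^+\cup U^-$. So $|\operatorname{Im}w|$ lies between two positive constants on it. By (1), $\operatorname{Im}(1/z)$ is bounded, whence $\arg z\to0$. The imaginary part of $A\log z+B$ therefore tends to $0$, and (1) gives the lower bound. $\square$

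### 1.3 Blowing up the multiplier $1$

Let $\lambda\neq1$ be close to $1$. The subgroup $\lambda^{\mathbb Z}$ of $\mathbb C^*$ lifts under the exponential to $\mathbb Z\log\lambda+2\pi i\mathbb Z$. After division by $\log\lambda$, this becomes $\mathbb Z+\sigma_n(\lambda)\mathbb Z$, where, for any integer $n$,
$$\sigma_n(\lambda)=n-\frac{2\pi i}{\log\lambda}.$$
This renormalised coordinate plays the role of the ratio $(\beta-r)/\alpha$ in [Ha].

With $\sigma_n(1)=\infty$, the map $\sigma_n$ is continuous near $1$ with values in the Riemann sphere. For $\lambda\ne1$, we have $|\lambda|\leq1$ if and only if $\operatorname{Im}\sigma_n(\lambda)\geq0$, and likewise with strict inequalities. The inverse of $\sigma_n$ is
$$\lambda_n(\sigma)=\exp\frac{2\pi i}{n-\sigma}.$$
Each bounded set $O\subset\mathbb C$ thus has infinitely many copies $\lambda_n(O)$, which accumulate at $1$.

The dynamical meaning of $\sigma$ is given by the theorem of Douady, Lavaurs and Shishikura (see [Do], [La], [S1, §4], [S2, §3]).

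**Theorem 1.4.** *Let $g_j\to f$ in $\mathcal P$, with $g_j(0)=0$ and $g_j'(0)=\lambda_{n_j}(\sigma_j)$, where $n_j\to+\infty$ and $\sigma_j\to\sigma\in\mathbb C$.*

*(a) The iterates $g_j^{n_j}$ converge to $z\mapsto\Psi(\Phi(z)+\sigma)$, locally uniformly on $\mathcal B$.*

*(b) There is a half-strip $Q=\{|\operatorname{Re}w-\xi|<1,\ \operatorname{Im}w>R_0\}$, and for large $j$ there are holomorphic maps $\Psi_j$ on $Q$ and $E_j$ on $\{\operatorname{Im}w>R_0\}$, with the following properties.*

- *$\Psi_j\to\Psi$ locally uniformly, and $\Psi_j(w)\to0$ as $\operatorname{Im}w\to+\infty$.*
- *$E_j$ commutes with $w\mapsto w+1$, and $E_j\to E$ uniformly.*
- *If $w,w'\in Q$ and $w'\equiv E_j(w)+\sigma_j \pmod 1$, then $\Psi_j(w')$ lies on the forward $g_j$-orbit of $\Psi_j(w)$.* $\square$

## 2. The component $H_d$

### 2.1 Captured points

Let $\operatorname{Im}\sigma>0$. We say that $w\in\mathbb C$ is *$\sigma$-captured* if all its iterates under $w\mapsto E(w)+\sigma$ are defined and their imaginary parts tend to $+\infty$.

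For $\delta>0$, choose $R(\delta)$ such that the half-plane $\operatorname{Im}w>R(\delta)$ lies in $U^+$ and $|E(w)-w|<\delta/4$ on it. If $\operatorname{Im}\sigma\geq\delta$, every point of this half-plane is $\sigma$-captured.

**Proposition 2.1.** *Let $Z$ be a compact set of pairs $(\sigma,z)$ such that $\operatorname{Im}\sigma>0$, $z\in\mathcal B$, and $\Phi(z)+\sigma$ is $\sigma$-captured. There is $\varepsilon>0$ with the following property. Suppose that $(\sigma,z)\in Z$ and*
$$n>1/\varepsilon,\qquad \|g-f\|<\varepsilon,\qquad g(0)=0,\qquad g'(0)=\lambda_n(\sigma).$$
*Then the disc $D(z,\varepsilon)$ lies in the basin of $0$ for $g$.*

*Proof.* By compactness it suffices to consider a sequence $(g_j)$ as in Theorem 1.4 and points $z_j\to z$, with $(\sigma,z)\in Z$. We show that $z_j$ is attracted to $0$ by $g_j$ for large $j$.

Put $\delta=\operatorname{Im}\sigma$, $w_0=\Phi(z)+\sigma$ and $w_{m+1}=E(w_m)+\sigma$. By (a) and induction,
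$$g_j^{(m+1)n_j}(z_j)\to\Psi(w_m).$$
Fix $m$ with $\operatorname{Im}w_m>R_1=\max\{R_0,R(\delta)\}$, and an integer $p$ with $w_m+p\in Q$.

Apply Hurwitz's theorem near $w_m+p$, to $\Psi_j$ if $p\geq0$ and to $g_j^{|p|}\circ\Psi_j$ if $p<0$. It gives points $w'_j\to w_m+p$ such that the $g_j$-orbits of $z_j$ and of $\Psi_j(w_j')$ meet.

For large $j$, the map $E_j+\sigma_j$ increases imaginary parts by at least $\delta/2$ on the half-plane $\operatorname{Im}w>R_1$. By (b), the orbit of $\Psi_j(w_j')$ accumulates at $0$. Since $0$ is attracting for $g_j$, this orbit converges to $0$. $\square$

**Proposition 2.2.** *For every $\sigma$ with $\operatorname{Im}\sigma>0$, the point $\Phi(c)+\sigma$ is $\sigma$-captured.*

*Proof.* The polynomial $g_n=\lambda_n(\sigma)f$ has an attracting fixed point at $0$ with non-zero multiplier. Its basin therefore contains a critical point with infinite orbit. Since $g_n(-1)=0$, this point is $c$. In particular the $g_n$-orbit of $c$ is bounded.

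Put $w_0(\sigma)=\Phi(c)+\sigma$ and $w_{m+1}(\sigma)=E(w_m(\sigma))+\sigma$. We show by induction that $w_m$ maps the upper half-plane into $U^+$.

Suppose that this holds for smaller indices. Then $w_m$ is holomorphic, and $\operatorname{Im}w_m(\sigma)\to+\infty$ as $\operatorname{Im}\sigma\to+\infty$. By Theorem 1.4(a),
$$\Psi(w_m(\sigma))=\lim_{n\to\infty}g_n^{(m+1)n}(c),$$
and this limit lies in $K$ because escaping is an open condition. The image of $w_m$ is thus a connected open subset of $\Psi^{-1}(K)$ that meets $U^+$. Hence it lies in $U^+$.

It follows that the functions $e^{2\pi iw_m}$ are bounded by $1$ on the upper half-plane. They tend to $0$ where $\operatorname{Im}\sigma$ is large. By Vitali's theorem they tend to $0$ everywhere. $\square$

### 2.2 The lower domain $U^-$

Let $\mathcal E=\Psi^{-1}(\mathbb C\setminus K)$ be the *escaping set*. It is open and periodic, and it lies in a horizontal strip. We need three facts about $\mathcal E$ and $U^-$.

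**Proposition 2.3.** *Every component of $\mathcal E$ is invariant under $w\mapsto w+1$.*

*Proof.* Let $y\in\mathcal E$. The points $\Psi(y-m)$ tend to $0$ as $m\to+\infty$. Since $J$ is locally connected, the inverse of the Böttcher map extends continuously to the unit circle. So the external angles of these points accumulate only at angles of rays landing at $0$.

For some large $m$, we can therefore join $\Psi(y-m)$ to such a ray by an equipotential arc very close to $0$. This arc and the tail of the ray lie in $\Pi$. Applying $\Psi^{-1}$, we find that the component of $\mathcal E$ containing $y-m$ contains the lifted tail.

The ray is fixed, so the lifted tail meets its own translate by $1$. This component is therefore invariant, and it contains $y$. $\square$

**Proposition 2.4.** *Let $h^-=\inf_{\mathcal E}\operatorname{Im}w$ and $h^+=\sup_{U^-}\operatorname{Im}w$. Then $h^-<h^+$.*

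*Proof.* The half-plane $\operatorname{Im}w<h^-$ lies in the interior of $\Psi^{-1}(K)$, hence in $U^-$. Suppose that $h^+\leq h^-$. Then $U^-$ equals this half-plane.

Its boundary line is mapped by $\Psi$ onto a connected subset of $\partial\mathcal B$ that is not a point. By Proposition 1.2, this subset contains an iterated preimage of $0$. After an integer translation, we obtain a point $w_0$ of the line with $\Psi(w_0)=0$.

Write $z(t)=\Psi(w_0+t)=at^p+O(t^{p+1})$, with $a\neq0$. For small real $t\neq0$ we have $z(t)\in J\setminus\{0\}$. By Proposition 1.3, $\arg z(t)\to0$ from both sides, so $a>0$ and $p$ is even.

For real $t$, the function $\operatorname{Im}(1/z(t))$ is given by a Laurent series with finitely many negative powers. By Proposition 1.3 it is bounded and bounded away from $0$, so it has a non-zero limit at $t=0$. Consequently $\operatorname{Im}z(r)$ and $\operatorname{Im}z(-r)$ have the same sign for small $r>0$.

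Now follow the semicircle $t=re^{-i\theta}$, $0\leq\theta\leq\pi$. A continuous argument of $z(t)$ goes from $\varepsilon_1$ to $-p\pi+\varepsilon_2$, where $\varepsilon_1$ and $\varepsilon_2$ are small, non-zero and of the same sign. If they are positive, it takes the value $0$. If they are negative, it takes the value $-2\pi$, since $p\geq2$.

In both cases $\Psi$ sends a point of $U^-$ to the positive real axis. This is impossible, since that axis escapes. $\square$

**Proposition 2.5.** *Let $N$ be a neighbourhood of a point $w_0\in\partial U^-$. Then $\operatorname{Im}E$ is unbounded above on $N\cap U^-$.*

*Proof.* By periodicity we may assume that $N$ is a disc on which $\Psi$ is univalent. Since $\mathcal B$ is a Jordan domain, $\Psi(w_0)$ has a neighbourhood $N'$ such that $N'\cap\mathcal B$ lies in a single component of $\Psi(N)\cap\mathcal B$. The preimage of this component in $N$ is connected and meets $U^-$, so it lies in $U^-$. Thus
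$$N'\cap\mathcal B\subset\Psi(N\cap U^-).$$

By Proposition 1.2 and Montel's theorem, the forward images of $N'\cap\mathcal B$ cover $\mathcal B$, except for at most two points. The function $\operatorname{Im}\Phi$ is $f$-invariant and unbounded above on $\mathcal B$. It is therefore unbounded above on $N'\cap\mathcal B$. $\square$

### 2.3 An isolated set of phases

By Proposition 2.4, a horizontal line can cut off a bump of $U^-$. We choose the position of the future critical value so that this line corresponds to $\operatorname{Im}\sigma=0$, that is, to $|\lambda|=1$.

**Proposition 2.6.** *There exist $\delta>0$, a point $w_*\in U^-$, and a bounded open set $O\subset\mathbb C$ containing $i\delta$, such that:*

1. *$\operatorname{Im}E(w_*)>R(\delta)$;*
2. *every $\sigma\in\partial O$ with $\operatorname{Im}\sigma\geq0$ satisfies $w_*-i\delta+\sigma\in\mathcal E$.*

*Proof.* By Proposition 2.4, there is $y\in\mathcal E$ with $\operatorname{Im}y<h^+$. Put $\delta=(h^+-\operatorname{Im}y)/3$. By periodicity, $\partial U^-$ contains a point of imaginary part $h^+$. Proposition 2.5 then gives $w_*\in U^-$ with
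$$\operatorname{Im}w_*>\operatorname{Im}y+2\delta,\qquad\operatorname{Im}E(w_*)>R(\delta).$$

By Proposition 2.3, there is a path $\gamma$ in $\mathcal E$ from $y$ to $y+1$. Close it up by the horizontal segment from $y+1$ to $y$, and call the resulting loop $\Gamma$.

Let $e(w)=e^{2\pi iw}$. The set $e(U^-)$ is connected, unbounded, and disjoint from the loop $e\circ\gamma$. So $e\circ\gamma$ has winding number $0$ about $e(w_*)$. The segment is mapped to a circle that encloses $e(w_*)$, since $\operatorname{Im}w_*>\operatorname{Im}y$. Hence $e\circ\Gamma$ has winding number $-1$ about $e(w_*)$.

By the argument principle, this number is the sum of the winding numbers of $\Gamma$ about the points $w_*+m$, for $m\in\mathbb Z$. After translating $\Gamma$ by an integer, we may therefore assume that $w_*$ lies in a bounded component $O'$ of $\mathbb C\setminus\Gamma$.

Put $O=O'-(w_*-i\delta)$. If $\sigma\in\partial O$, then $w_*-i\delta+\sigma$ lies on $\Gamma$. If it lies on the segment, then $\operatorname{Im}\sigma<-\delta$. Otherwise it lies in $\mathcal E$. $\square$

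We fix $\delta$, $w_*$ and $O$ from now on. The two properties are unchanged if an integer is added to $w_*$.

### 2.4 Realisation in $\mathcal H$

We now construct polynomials of phase $i\delta$ with a critical orbit passing near $\Psi(w_*)$. We must show that their critical points lie in the *immediate* basin. To do so, we deform them through hyperbolic maps to a phase with large imaginary part, where this can be checked directly.

Choose a path $\eta$ in $U^-$ from $w_*$ to $w_*+1$, and a path $\eta_c$ in $\mathcal B$ from $c$ to $f(c)$. After adding an integer to $w_*$ and $\eta$, we may assume that $\eta$ lies in the right half-plane on which $\chi$ is defined. Choose $s_1>\delta$ so large that
$$\operatorname{Im}E+s_1>R(\delta)\ \text{ on }\eta,\qquad\operatorname{Im}\Phi+s_1>R(\delta)\ \text{ on }\eta_c.\tag{2}$$
For $s\in[\delta,s_1]$, put
$$z_s=\chi(w_*-is),\qquad\text{so that}\qquad\Phi(z_s)+is=w_*.$$
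The path $\eta'=\chi(\eta-is_1)$ joins $z_{s_1}$ to $f(z_{s_1})$.

Let $Z$ be the compact set consisting of the following pairs:

- $(is,c)$ and $(is,z_s)$, for $s\in[\delta,s_1]$;
- $(is_1,z)$, for $z\in\eta_c\cup\eta'$.

By Proposition 2.2, Proposition 2.6(1) and (2) above, the set $Z$ satisfies the hypothesis of Proposition 2.1. Let $\varepsilon$ be the resulting constant.

Consider the family
$$g_{\lambda,u}(z)=u+(1+z)^{d-1}\big((\lambda+(d-1)u)z-u\big),$$
for $(\lambda,u)$ near $(1,0)$. We have $g_{1,0}=f$, and $g_{\lambda,u}$ fixes $0$ with multiplier $\lambda$. The point $-1$ is critical of multiplicity $d-2$, with critical value $u$. The remaining critical point is close to $c$.

For small $r>0$, the maps $g_{1,u}$ with $|u|\leq r$ share an attracting petal at $0$, and a fixed iterate sends all the $z_s$ into it. Hence
$$\varepsilon_k=\sup\{|g_{1,u}^k(z_s)|:\ |u|\leq r,\ s\in[\delta,s_1]\}$$
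tends to $0$ as $k\to\infty$.

Take $k$ with $2\varepsilon_k<r$. Choose $n_k\geq k$ such that $|g^k_{\lambda_n(is),u}(z_s)|\leq2\varepsilon_k$ for all $n\geq n_k$, $|u|\leq r$ and $s\in[\delta,s_1]$. By Rouché's theorem, the equation
$$u=g^k_{\lambda_n(is),u}(z_s)\tag{3}$$
has a unique solution in the disc $|u|<r$. This solution depends continuously on $s$ and satisfies $|u|\leq2\varepsilon_k$. Let $G_{k,n,s}$ be the corresponding polynomial.

As $k\to\infty$, we have $G_{k,n,s}\to f$ uniformly in $n\geq n_k$ and $s$. For fixed $k$, as $n\to\infty$, the polynomials $G_{k,n,\delta}$ converge to the polynomial $F_k$ obtained by solving (3) with $s=\delta$ and multiplier $1$. It satisfies
$$F_k(0)=0,\qquad F_k'(0)=1,\qquad F_k(-1)=F_k^k(z_\delta),\tag{4}$$
and $F_k\to f$ as $k\to\infty$.

**Proposition 2.7.** *If $k$ is large, then $G_{k,n,s}\in\mathcal H$ for all $n\geq n_k$ and all $s\in[\delta,s_1]$.*

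*Proof.* Take $k$ so large that Proposition 2.1 applies to all these polynomials. Then the critical point near $c$ and the point $z_s$ are attracted to $0$. By (3), so is the critical point $-1$. The path $s\mapsto G_{k,n,s}$ therefore consists of hyperbolic maps, and it suffices to treat $g=G_{k,n,s_1}$.

By Proposition 2.1, the $\varepsilon$-neighbourhoods of $\eta_c$ and of $\eta'$ lie in the basin of $0$ for $g$. Both are connected. For large $k$, the first contains the critical point $c'$ near $c$ together with $g(c')$. The second contains $z_{s_1}$ together with $g(z_{s_1})$.

A component of the basin that contains a point and its image is invariant, so it is the immediate basin $B$. Hence $c'\in B$ and $z_{s_1}\in B$. By (3), $g(-1)\in B$.

The map $g:B\to B$ has degree at least $2$. On the component of $g^{-1}(B)$ containing $-1$, the map $g$ has degree at least $d-1$. Since the total degree is $d$, this component is $B$. All the critical points of $g$ thus lie in $B$. $\square$

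The critical values depend continuously on the polynomial, and $F_k^k$ is non-constant. So by (4) and Rouché's theorem, there is an open ball $\mathcal N_k\subset\mathcal P$ centred at $F_k$, of radius at most $1/k$, with the following property:

$(*)$ For every $g\in\mathcal N_k$, each of the $d-2$ critical points of $g$ near $-1$ has its critical value in $g^k\big(D(z_\delta,1/k)\big)$.

Put
$$\Omega_k=\{F\in\mathcal N_k:\ F(0)=0,\ F'(0)=1\},$$
and for $F\in\Omega_k$ define
$$F^{(n)}(z)=F(z)+(\lambda_n(i\delta)-1)z.$$

**Proposition 2.8.** *If $k$ is large and $F\in\Omega_k$, then $F^{(n)}\in\mathcal H$ for all large $n$. In particular $\Omega_k\subset\partial\mathcal H$.*

*Proof.* For large $n$, both $F^{(n)}$ and $G_{k,n,\delta}$ lie in $\mathcal N_k$. So does the segment between them. Every polynomial on this segment fixes $0$ with multiplier $\lambda_n(i\delta)$. By $(*)$ and Proposition 2.1, all its critical points are attracted to $0$. Proposition 2.7 then shows that the segment lies in $\mathcal H$.

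Finally, $F^{(n)}\to F$, and $F$ is not hyperbolic. $\square$

### 2.5 Failure of local connectivity

We first check that the multiplier is a continuous function on $\overline{\mathcal H}$ near $f$.

**Proposition 2.9.** *Every $g\in\overline{\mathcal H}$ close to $f$ has exactly one non-repelling fixed point $\alpha(g)$. This point and its multiplier $\lambda(g)$ depend continuously on $g$, and $\alpha(f)=0$.*

*Proof.* The non-zero fixed points of $f$ are the points $\zeta-1$, where $\zeta^{d-1}=1$ and $\zeta\neq1$. Their multipliers are $d-(d-1)\zeta^{-1}$, so they are repelling. Thus only the two fixed points of $g$ near $0$, counted with multiplicity, can be non-repelling. At least one of them is.

Suppose that they are distinct, with multipliers $\mu$ and $\mu'$. The sum $\frac1{1-\mu}+\frac1{1-\mu'}$ is close to the holomorphic index of $f$ at $0$, which is
$$\operatorname{Res}_{z=0}\frac{1}{z-f(z)}=\frac{d-2}{2(d-1)}<\frac12.$$
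If both points were non-repelling, each term would have real part at least $\frac12$. This proves uniqueness. Continuity follows, since a limit of non-repelling fixed points is non-repelling. $\square$

**Theorem 2.10.** *For all large $k$, the space $\overline{\mathcal H}$ is not locally connected at any point of $\Omega_k$.*

*Proof.* Suppose the contrary. Then for infinitely many $k$, some $F\in\Omega_k$ has a connected neighbourhood $V_k$ in $\overline{\mathcal H}$ contained in $\mathcal N_k$. By Proposition 2.8, we can choose $n=n(k)\geq k$ with $F^{(n)}\in V_k$.

By Proposition 2.9, the function
$$g\longmapsto\sigma_n(\lambda(g))$$
is continuous from $V_k$ to the Riemann sphere. It takes the value $i\delta\in O$ at $F^{(n)}$ and the value $\infty$ at $F$. Since $V_k$ is connected and $O$ is bounded, there is $g_k\in V_k$ at which it takes a value $\tau_k\in\partial O$.

We have $\operatorname{Im}\tau_k\geq0$, because $|\lambda(g_k)|\leq1$. After extraction, $\tau_k$ converges to some $\tau\in\partial O$ with $\operatorname{Im}\tau\geq0$. Since $\Phi(z_\delta)=w_*-i\delta$, Proposition 2.6(2) gives
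$$\Psi(\Phi(z_\delta)+\tau)\notin K.\tag{5}$$

Conjugate $g_k$ by the translation taking $\alpha(g_k)$ to $0$, and keep the same name. As $\alpha(g_k)\to0$, we still have $g_k\to f$. Moreover $g_k(0)=0$ and $g_k'(0)=\lambda_{n(k)}(\tau_k)$.

By $(*)$, there are points $x_k\to z_\delta$ such that the $g_k$-orbit of $x_k$ contains a critical value of $g_k$. Theorem 1.4(a) gives
$$g_k^{n(k)}(x_k)\longrightarrow\Psi(\Phi(z_\delta)+\tau).$$
By (5), the point $x_k$ escapes under $g_k$ for large $k$. So a critical point of $g_k$ escapes. This contradicts $g_k\in\overline{\mathcal H}$. $\square$

Every polynomial near $F_k$ with a fixed point of multiplier $1$ is conjugate, by a small translation, to an element of $\Omega_k$. So the conjugates of the elements of $\Omega_k$ contain a non-empty open subset of $\mathrm{Per}_1(1)$. Together with Proposition 1.1(1), this proves the theorem stated in the introduction.

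### 2.6 Self-bumping

Proposition 1.1(2) gives the following consequence.

**Corollary 2.11.** *Let $d\geq3$, and let $F$ be a point of the open subset of $\mathrm{Per}_1(1)$ constructed above. There is a ball $V$ centred at $F$ such that every neighbourhood of $F$ meets infinitely many components of $V\cap H_d$. In particular $H_d$ self-bumps at $F$, and $\overline{H_d}$ is not a topological manifold with boundary.* $\square$

## References

[Br] K. Bromberg, *The space of Kleinian punctured torus groups is not locally connected*, Duke Math. J. 156 (2011); arXiv:0901.4306.

[Do] A. Douady, *Does a Julia set depend continuously on the polynomial?*, Proc. Sympos. Appl. Math. 49 (1994), 91–138.

[DH] A. Douady and J. H. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. d'Orsay, 1984–1985.

[Ha] T. Haettel, *L'espace des sous-groupes fermés de $\mathbb R\times\mathbb Z$*, arXiv:0905.3290.

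[La] P. Lavaurs, *Systèmes dynamiques holomorphes : explosion de points périodiques paraboliques*, thesis, Orsay, 1989.

[Lu] Y. Luo, *On geometrically finite degenerations I: boundaries of main hyperbolic components*, arXiv:2101.07880.

[Ma] A. Magid, *Deformation spaces of Kleinian surface groups are not locally connected*, Geom. Topol. 16 (2012); arXiv:1003.4541.

[M1] J. Milnor, *Dynamics in one complex variable*, 3rd ed., Ann. of Math. Studies 160, Princeton, 2006.

[M2] J. Milnor, *Hyperbolic components*, with an appendix by A. Poirier, Contemp. Math. 573 (2012), 183–232.

[M3] J. Milnor, *Hyperbolic component boundaries*, lecture, 2014.

[S1] M. Shishikura, *The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets*, Ann. of Math. 147 (1998), 225–267.

[S2] M. Shishikura, *Bifurcation of parabolic fixed points*, in *The Mandelbrot set, theme and variations*, London Math. Soc. Lecture Note Ser. 274 (2000), 325–363.
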